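\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\td}[1]{\widetilde{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\ul}[1]{\underline{#1}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\triv}{\mathrm{triv}}
\newcommand{\CAlg}{\mathrm{CAlg}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{rmk}[equation]{Remark}
\numberwithin{equation}{section}

\title[Finite complexes at a single height]{Unstable periodic homotopy of finite complexes at a single height}
\author{Claude}
\date{Autonomous unpublished manuscript}

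\begin{document}

\begin{abstract}
We show that if a map of simply connected finite complexes is an isomorphism on $v_h$-periodic homotopy groups, for one prime and one height $h \ge 1$, then it is an isomorphism on all but finitely many rational homotopy groups. In particular, a rationally hyperbolic finite complex has nonzero $v_h$-periodic homotopy at every prime and every height. The proof compares a space with its Morava $E$-theory cochains, following Behrens and Rezk, and rests on a form of the Sullivan conjecture for these cochains which lowers the height by one.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a finite spectrum, and fix a prime $p$. Ravenel \cite{Ravenel} proved that if $K(h)_*X$ vanishes, then so does $K(h-1)_*X$. Thus a finite spectrum with nonzero rational homology is visible at every chromatic height, and a map of finite spectra which is a $K(h)$-equivalence for a single $h$ is a rational equivalence.

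The corresponding invariants of a space are its $v_h$-periodic homotopy groups, which are encoded by the Bousfield--Kuhn functor $\Phi_h$ \cite{Bousfield01}, \cite{Kuhn}. Here the heights are much more independent. The space $SU$ has infinitely many nonzero rational homotopy groups, but $\Phi_h SU \simeq *$ for all $h \ge 2$. Finite complexes should be more rigid, as they are in the theorems of Serre \cite{Serre} and McGibbon--Neisendorfer \cite{MN} on the nonvanishing of homotopy groups. The closest result in the literature known to us is due to Barthel, Heuts and Meier \cite{BHM}: a map of simply connected finite complexes which is a $v_h$-periodic equivalence for \emph{all} $h \ge 0$ is a $p$-local equivalence. A $p$-locally nontrivial complex of this kind therefore has periodic homotopy at some height.

This leaves open what a prescribed height detects. Height one is special, because a space with no $v_1$-periodic homotopy has a $K(1)$-acyclic connected cover \cite{Bousfield94}. For $h \ge 2$ the lower heights also contribute to $K(h)$-homology, as the example of $SU$ shows (see \cite{BHS} for a detailed comparison). Our main result (Theorem~\ref{thm:main}) is an unstable analog of the consequences of Ravenel's theorem recalled above.

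\begin{thm*}
There is an integer $c$, depending only on $p$, with the following property. Let $f : X \to X'$ be a map of simply connected finite complexes, and suppose that $\Phi_h(f)$ is a $K(h)$-equivalence for some $h \ge 1$. Then $\pi_n(f) \otimes \QQ$ is an isomorphism for all $n \ge h + c$.
\end{thm*}

The hypothesis holds whenever $f$ is a $v_h$-periodic equivalence. Some low degrees must be excluded, since $S^{2n+1} \to \mathbb{CP}^n$ is a $v_h$-periodic equivalence for every $h \ge 1$.

A simply connected finite complex is \emph{rationally hyperbolic} if its rational homotopy is infinite dimensional, and \emph{rationally elliptic} otherwise. Taking $X' = *$ settles the question of which heights occur in the hyperbolic case: all of them do, at every prime, even after $K(h)$-localization (Corollary~\ref{cor:hyperbolic}). We do not settle the elliptic case, which includes the rationally trivial complexes. There we obtain nonvanishing in a range of heights, together with a criterion for nonvanishing at all heights above a given one (Theorem~\ref{thm:propagate}).

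The starting point is the idea of Behrens and Rezk \cite{BR} that $\Phi_h X$ can be studied through the $K(h)$-local $E_\infty$ algebra of cochains on $X$. Their comparison map takes values in the topological Andr\'e--Quillen cohomology of this algebra, which is the tangent spectrum of its space of points. We keep the whole space of points $\wh{X}(E_h)$. The comparison need not be an equivalence, and we never require it to be one. What matters is that the target remembers the finiteness of $X$. For a cyclic $p$-group $G$, every map $BG \to \wh{X}(E_h)$ becomes constant at height $h-1$, coherently in families (Theorem~\ref{thm:sullivan}). Consequently, if the comparison map is trivial at height $h$, then it is trivial in a suitable sense at height $h-1$, at the cost of one loop. Descending to height one, we reach a contradiction with an explicit calculation for odd spheres.

Several other ideas are borrowed. Theorem~\ref{thm:sullivan} is a finite height relative of Miller's theorem \cite{Miller}. Its proof uses the fact that the diagonal of a finite complex becomes invertible under the Tate construction, as in the work of Nikolaus--Scholze \cite{NS} and Yuan \cite{Yuan}; see also \cite{BS}. Lemma~\ref{lem:induction} is an unstable form of the induction theorems of \cite{HKR} and \cite{MNN}. The calculation at height one is modelled on Mahowald--Thompson \cite{MT}, and the use of maps out of classifying spaces to rule out exponents goes back to Neisendorfer--Selick \cite{NeiS}.

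\subsection*{Organization of the paper}
Section~\ref{sec:recollections} recalls Bousfield's unstable localizations. In Section~\ref{sec:comparison} we define the comparison map and show that it detects rational homotopy. In Section~\ref{sec:sullivan} we prove the constancy theorem. Section~\ref{sec:tate} studies an unstable Tate construction, which is used in Section~\ref{sec:descent} to pass from one height to the next. Section~\ref{sec:spheres} contains the calculation at height one, and the main theorem is proved in Section~\ref{sec:main}.

\subsection*{Conventions}
\begin{itemize}
\item We work with $\infty$-categories, and all limits are homotopy limits. Spaces are pointed unless we say otherwise, and ``null'' means pointed null-homotopic.
\item $\Phi_t$ is the telescopic Bousfield--Kuhn functor at height $t \ge 1$. It takes values in $T(t)$-local spectra and preserves finite limits. The $v_0$-periodic homotopy groups are the rational ones.
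\item $S$ is the sphere spectrum, and $\CAlg$ is the category of $E_\infty$ rings.
\item $G$ always denotes a nontrivial finite cyclic $p$-group.
\end{itemize}

\section{Recollections on unstable localizations}\label{sec:recollections}

The material recalled here is due to Bousfield \cite{Bousfield94}, \cite{Bousfield01}, in the formulation of \cite[\S3]{Heuts}.

\subsection*{Local spaces}
For each $t \ge 1$ fix a finite suspension $V_t$ of type $t$. Let $d_t$ be the lowest degree in which its reduced mod $p$ homology is nonzero, and arrange that $d_1 \le d_2 \le \cdots$. Call a space $Z$ \emph{$t$-local} if $\Map_*(V,Z) \simeq *$ for $V = V_{t+1}$ and for the Moore spaces $V = S^2 \cup_\ell e^3$ at primes $\ell \ne p$. Such spaces are closed under limits, and a $(t-1)$-local space is $t$-local. By the thick subcategory theorem, if $Z$ is $t$-local and $C$ is a $K(t)$-acyclic finite complex, then
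\begin{equation}\label{eq:thick}
\Map_*(\Sigma^a C, Z) \simeq * \qquad \text{for } a \gg 0.
\end{equation}

Let $L_tY$ be the $V_{t+1}$-nullification of the $p$-localized $d_{t+1}$-connected cover of $Y$. It is $t$-local, and has the same $v_i$-periodic homotopy as $Y$ for $1 \le i \le t$. The space $L_0Y$ is rational. If $Z$ is $t$-local, then $L_tZ$ is its $d_{t+1}$-connected cover.

\subsection*{Monochromatic spaces}
For $t \ge 1$, let $M_tY$ be the $d_{t+1}$-connected cover of the fiber of $L_tY \to L_{t-1}Y$. Let $\mc{M}_t$ be the category of $d_{t+1}$-connected $t$-local spaces whose $v_i$-periodic homotopy vanishes for $0 \le i < t$. We shall use the following facts.
\begin{enumerate}
\item The functor $M_t$ takes values in $\mc{M}_t$, and $\Phi_tM_tY \simeq \Phi_tY$. On $t$-local spaces, $M_t$ is right adjoint to the inclusion of $\mc{M}_t$.
\item The functor $\Phi_t : \mc{M}_t \to \Sp_{T(t)}$ is monadic \cite{EHMM}. In particular it is conservative and preserves limits.
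\item Its left adjoint $\Theta_t$ satisfies $L_{T(t)}\Sigma^\infty \Theta_t D \simeq D$, and by \cite{Heuts}
$$ \Phi_t \Theta_t D \simeq L_{T(t)} \bigvee_{n \ge 1} (\partial_n(\mathrm{Id}) \wedge D^{\wedge n})_{h\Sigma_n}. $$
\end{enumerate}
It follows that $M_t$ preserves finite limits of arbitrary spaces, and all limits of $t$-local spaces. We write $L^T = M_t\Map_*(T,L)$ for the cotensor of $L \in \mc{M}_t$ by a space $T$. Thus
$$ (M_tZ)^T \simeq M_t\Map_*(T,Z) \qquad \text{if $Z$ is $t$-local.} $$

Each functor $M_s\Map_*(T,-)$ inverts the maps which are isomorphisms on homotopy groups in large degrees. We may therefore ignore connected covers when applying it. In particular, it takes $M_tY \to L_tY \to L_{t-1}Y$ to a fiber sequence.

\begin{lem}\label{lem:top}
Suppose that $K(h)_*\Phi_hY = 0$, and that $\Map_*(T,Z) \simeq *$ for every $K(h)$-acyclic space $T$. Then every map $M_hY \to M_hZ$ is null.
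\end{lem}

\begin{proof}
The space $Z$ is $h$-local. By (2), $M_hY$ is a colimit in $\mc{M}_h$ of the objects $\Theta_h(\Phi_h\Theta_h)^n\Phi_hY$. By (3) these spaces are $K(h)$-acyclic, and by (1) the space of maps from each of them to $M_hZ$ is contractible.
\end{proof}

\begin{lem}\label{lem:test}
If $T$ is $d_2$-connected and rationally acyclic, then for every $Y$ we have $\Map_*(T,M_1Y) \simeq \Map_*(T,L_1Y)$. If $Y$ is $1$-local, this is also $\Map_*(T,Y)$.
\end{lem}

\begin{proof}
Passing to a $d_2$-connected cover does not affect $\Map_*(T,-)$, and $\Map_*(T,L_0Y)$ is contractible.
\end{proof}

\section{The comparison map}\label{sec:comparison}

\subsection*{Points of cochain algebras}
For an unpointed finite complex $X$ and an $E_\infty$ ring $R$, put
$$ \wh{X}(R) = \Map_{\CAlg}(S^{X_+}, R). $$
Evaluation at points of $X$ gives a natural map $X \to \wh{X}(R)$, and for any unpointed space $T$ we have $\Map(T,\wh{X}(R)) \simeq \wh{X}(R^{T_+})$.

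From now on we fix a pointed map $f : X \to X'$ of simply connected finite complexes, with fiber $Y$. Let $Z(R)$ be the fiber of $\wh{X}(R) \to \wh{X'}(R)$, so that
$$ Z(R) = \Map_{\CAlg}(A,R), \qquad A = S^{X_+} \wedge_{S^{X'_+}} S. $$
We refer to the induced map
$$ u_R : Y \to Z(R) $$
as the \emph{comparison map}.

If $R$ is $K(t)$-local and $T$ is $K(t)$-acyclic, then $R \to R^{T_+}$ is an equivalence. Hence
\begin{equation}\label{eq:Zlocal}
\Map_*(T,Z(R)) \simeq *.
\end{equation}
In particular $Z(R)$ is $t$-local.

\subsection*{Detecting rational classes}

\begin{lem}\label{lem:detect}
Suppose that $g : S^n \to Y$ has infinite order, with $n \ge 2$. Then there are an integer $N \ne 0$ and a map $\ell_R : \Omega Z(R) \to \Omega^\infty \Sigma^{n-1}R$, natural in $R$, such that the composite
$$ S^{n-1} \xrightarrow{g} \Omega Y \xrightarrow{\Omega u_R} \Omega Z(R) \xrightarrow{\ell_R} \Omega^\infty\Sigma^{n-1}R $$
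is $N$ times the unit.
\end{lem}

\begin{proof}
We have $\Omega Z(R) = \Map_{\CAlg}(B,R)$ with $B = S \wedge_A S$, and $g$ gives an augmented map $B \to S^{S^{n-1}_+}$.

Since $X$ and $X'$ are finite and $X'$ is simply connected, the Eilenberg--Moore theorem identifies $A \otimes \QQ$ with the rational cochains of $Y$. The space $Y$ is connected, nilpotent and of finite type. Let $\Lambda U$ be its minimal Sullivan model, so that $U^n = \Hom(\pi_nY,\QQ)$. Then $B \otimes \QQ$ is modelled by the free graded commutative algebra on the shift of $U$, with zero differential, and the map induced by $g$ evaluates $U^n$ on $g$ (see \cite{FHT}).

Clearing denominators, we find an element $b$ in $\pi_{1-n}$ of the augmentation ideal of $B$ whose image in $\pi_{1-n}(S^{S^{n-1}}) = \ZZ$ is some $N \ne 0$. Let $\ell_R$ be evaluation at $b$.
\end{proof}

\section{Maps out of classifying spaces}\label{sec:sullivan}

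\subsection*{The proper Tate construction}
For a Borel $G$-spectrum $D$, let $D^{\tau G}$ be the geometric fixed points of the associated cofree $G$-spectrum. This functor is exact and lax symmetric monoidal. It vanishes on spectra induced from proper subgroups, and it receives a lax monoidal transformation from $D^{hG}$.

For an $E_\infty$ ring $R$ with trivial action we get two maps of $E_\infty$ $R$-algebras
$$ \can, \ \triv : R^{BG_+} \to R^{\tau G}. $$
The first is the canonical one. The second is restriction to the base point of $BG$, followed by the unit. If $R$ is complex oriented, then $\can$ is the localization which inverts the Euler class $e$ of a character whose kernel has index $p$.

\begin{lem}\label{lem:frobenius}
The maps $\wh{X}(\can)$ and $\wh{X}(\triv)$ are homotopic, naturally in the unpointed finite complex $X$.
\end{lem}

\begin{proof}
Put $C = S^{X_+}$, with trivial $G$-action. Then $\wh{X}(R^{BG_+})$ is the space $\Map^G(C,R)$ of equivariant $E_\infty$ maps.

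Let $P$ be the cochain algebra of $\Map(G,X)$. Since $X$ is finite, $P$ is the $E_\infty$ ring with $G$-action induced from $C$. Hence $\Map^G(P,R) \simeq \wh{X}(R)$. The diagonal of $X$ gives an equivariant map $\mu : P \to C$, and
$$ \mu^* : \Map^G(C,R) \to \Map^G(P,R) \simeq \wh{X}(R) $$
is restriction to the base point of $BG$.

The $G$-complex $\Map(G,X)$ is obtained from the diagonal by attaching finitely many cells with proper isotropy. Therefore $\mu^{\tau G}$ is an equivalence. Now $\wh{X}(\can)$ sends an equivariant map $\phi : C \to R$ to the composite
$$ C \to C^{\tau G} \xrightarrow{(\mu^{\tau G})^{-1}} P^{\tau G} \xrightarrow{(\phi\mu)^{\tau G}} R^{\tau G}. $$
So $\wh{X}(\can)$ factors naturally through $\mu^*$. Precomposing with the section $\wh{X}(R) \to \wh{X}(R^{BG_+})$ of $\mu^*$ identifies the second factor with the map induced by the unit $R \to R^{\tau G}$.
\end{proof}

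\subsection*{The constancy theorem}

\begin{thm}\label{thm:sullivan}
Let $R$ be a complex orientable $E_\infty$ ring. The map
$$ \Map_*(BG,Z(R)) \to \Map_*(BG,Z(R^{\tau G})) $$
induced by the unit is null.
\end{thm}

\begin{proof}
Put $R' = R^{\tau G}$, and let $G_1$ and $G_2$ be two copies of $G$. We compare three maps $R^{BG_+} \to (R')^{BG_{1+}}$. The map $j$ is induced by the unit $R \to R'$. The map $j_0$ is restriction to the base point, followed by the unit. The third is the composite
$$ \sigma : R^{BG_+} \xrightarrow{m^*} (R^{BG_{1+}})^{BG_{2+}} \xrightarrow{\can} (R^{BG_{1+}})^{\tau G_2} \to (R^{\tau G_2})^{BG_{1+}}, $$
where $m : G_1 \times G_2 \to G$ is the multiplication.

Replacing $\can$ by $\triv$ in this composite gives $j$. Lemma~\ref{lem:frobenius}, applied to the ring $R^{BG_{1+}}$, thus gives $\wh{X}(\sigma) \simeq \wh{X}(j)$.

On the other hand, the restriction of $\sigma(e)$ to the base point of $BG_1$ is $\can(e)$, which is a unit. As $BG_1$ is connected, $\sigma(e)$ is a unit. Hence $\sigma \simeq \sigma' \circ \can$ for a map of $E_\infty$ $R$-algebras $\sigma' : R' \to (R')^{BG_{1+}}$. Since $\sigma' \circ \triv \simeq j_0$, Lemma~\ref{lem:frobenius} gives $\wh{X}(\sigma) \simeq \wh{X}(j_0)$.

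We have obtained a homotopy $\wh{X}(j) \simeq \wh{X}(j_0)$, natural in $X$. It induces a pointed homotopy $Z(j) \simeq Z(j_0)$. Therefore the map in the statement becomes null in the free mapping space $\Map(BG,Z(R'))$, and so it lifts along $\Omega Z(R') \to \Map_*(BG,Z(R'))$. This last map is null, because evaluation at the base point has a section.
\end{proof}

\begin{cor}\label{cor:tower}
For each $G$ and each $h \ge 1$ there are maps of $E_\infty$ rings
$$ E_h \to E_{h-1} \to \cdots \to E_1, $$
where $E_t$ is a Lubin--Tate theory of height $t$ with algebraically closed residue field, such that each map $\Map_*(BG,Z(E_t)) \to \Map_*(BG,Z(E_{t-1}))$ is null.
\end{cor}

\begin{proof}
Start with any such $E_h$, and suppose $E_t$ has been chosen, with $t \ge 2$. The ring $E_t^{\tau G}$ is not $K(t-1)$-acyclic \cite{BHNNNS}. Burklund, Schlank and Yuan \cite[Thm.~D]{BSY} prove that every nonzero $T(t-1)$-local $E_\infty$ ring maps to a Lubin--Tate theory of height $t-1$ with algebraically closed residue field. This gives a map $E_t^{\tau G} \to E_{t-1}$, and Theorem~\ref{thm:sullivan} applies.
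\end{proof}

\section{An unstable Tate construction}\label{sec:tate}

Fix $t \ge 2$. Define a functor $\mc{T} : \mc{M}_t \to \mc{M}_{t-1}$ by
$$ \mc{T}L = M_{t-1}\Map_*(BG,L) \simeq M_{t-1}\Map_*(BG_+,L). $$
The two descriptions agree because $M_{t-1}L \simeq *$. The aim of this section is the following substitute for a transfer.

\begin{prop}\label{prop:retract}
There is a natural map $r_L : \mc{T}(L^{BG}) \to \mc{T}L$ which admits a section for every $L \in \mc{M}_t$.
\end{prop}

\subsection*{Induction from cyclic subgroups}
Let $H = G_1 \times G_2$ be the product of two copies of $G$. Fix $L \in \mc{M}_t$, and consider the presheaf on the orbit category of $H$ given by
$$ \ul{M}(H/J) = M_{t-1}\Map_*(BJ_+,L), \qquad BJ = (H/J)_{hH}. $$

We shall need the sharpness of chromatic Smith theory, proved in \cite{BHNNNS} (see also \cite{KL}): there is a finite pointed $(C_p \times C_p)$-complex $W$ which is $K(t)$-acyclic, and whose fixed point space is not $K(t-1)$-acyclic.

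\begin{lem}\label{lem:induction}
The object $\ul{M}(H/H)$ is the limit of $\ul{M}$ over the orbits with cyclic isotropy.
\end{lem}

\begin{proof}
It suffices to prove this for the presheaf of spectra $\mc{E} = \Phi_{t-1}\ul{M}$. For a subgroup $J$ and a pointed $J$-complex $T$, let $\map^J(T,\mc{E})$ be the spectrum of maps of presheaves on the orbit category of $J$. It is $T(t-1)$-local. If $T$ is finite, then, since $\Phi_{t-1}$ preserves finite limits,
\begin{equation}\label{eq:finiteT}
\map^J(T,\mc{E}) \simeq \Phi_{t-1}\bigl(\Map_*(T,L)^{hJ}\bigr).
\end{equation}

Let $\mc{F}$ be the family of cyclic subgroups. We show by induction on $|J|$ that $\map^J(\td{E}\mc{F},\mc{E}) \simeq *$; the case $J = H$ is the lemma. If $J$ is cyclic, then $\td{E}\mc{F}$ is $J$-contractible. Otherwise, let $\mc{P}$ be the family of proper subgroups of $J$. There is a cofiber sequence of $J$-spaces
$$ E\mc{P}_+ \wedge \td{E}\mc{F} \to \td{E}\mc{F} \to \td{E}\mc{P}. $$
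The inductive hypothesis disposes of the first term. It remains to show that $D = \map^J(\td{E}\mc{P},\mc{E})$ is contractible.

Let $J$ act on $W$ through a surjection $J \to C_p \times C_p$. By (\ref{eq:thick}), an iterated loop space of $\Map_*(W,L)$ is contractible. The same then holds for its homotopy fixed points under any subgroup of $J$. By (\ref{eq:finiteT}), the spectrum $\map^J(W \wedge T,\mc{E})$ vanishes when $T$ is an orbit with a disjoint base point, and hence for all $T$. Take $T = \td{E}\mc{P}$. Since $W^J \wedge \td{E}\mc{P} \to W \wedge \td{E}\mc{P}$ is a $J$-equivalence, the function spectrum $F(W^J,D)$ is contractible. But $W^J$ has type at most $t-1$ and $D$ is $T(t-1)$-local, so $D \simeq *$.
\end{proof}

\subsection*{Construction of the section}

\begin{proof}[Proof of Proposition~\ref{prop:retract}]
Since $\ul{M}(H/1) = M_{t-1}L \simeq *$, the limit in Lemma~\ref{lem:induction} may be taken over the orbits with nontrivial cyclic isotropy. This category is a disjoint union, indexed by the subgroup of order $p$ in the isotropy group. Hence
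\begin{equation}\label{eq:product}
\ul{M}(H/H) \simeq \prod_{\Lambda \le H,\ |\Lambda| = p} N_\Lambda.
\end{equation}
Let $\Delta \le H$ be the diagonal, and consider the restriction maps
\begin{align*}
\alpha &: \ul{M}(H/H) \to \ul{M}(H/G_1)^{hG_2}, \\
\beta &: \ul{M}(H/H) \to \ul{M}(H/G_2), \\
\rho &: \ul{M}(H/H) \to \ul{M}(H/\Delta) = \mc{T}L.
\end{align*}
Each factors through the projection to a single factor of (\ref{eq:product}). The three factors are different, because $G_1$, $G_2$ and $\Delta$ have different subgroups of order $p$.

We claim that $\mc{T}(L^{BG})$ is the fiber of $(\alpha,\beta)$. Put $Y_1 = \Map_*(BG_1,L)$, so that $L^{BG} = M_tY_1$. The fiber of $\beta$ is $M_{t-1}\Map_*(BG_{2+},Y_1)$. As $M_{t-1}L \simeq *$, we have $M_{t-1}Y_1 \simeq \ul{M}(H/G_1)$. The restriction of $\alpha$ to the fiber of $\beta$ is therefore the canonical map
$$ M_{t-1}\Map_*(BG_{2+},Y_1) \to (M_{t-1}Y_1)^{BG_{2+}} \simeq M_{t-1}\Map_*(BG_{2+},L_{t-1}Y_1). $$
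Its fiber is $M_{t-1}\Map_*(BG_{2+},M_tY_1) = \mc{T}(L^{BG})$, as claimed.

Define $r_L$ to be the restriction of $\rho$ to this fiber. The projection $H \to G_2 \cong \Delta$ induces a section $s$ of $\rho$. Let $\varepsilon$ be the endomorphism of (\ref{eq:product}) which is the identity on the factor belonging to $\Delta$ and null on the others. Then $\varepsilon s$ is again a section of $\rho$, and $(\alpha,\beta) \circ \varepsilon s$ is null. A lift of $\varepsilon s$ to the fiber is a section of $r_L$.
\end{proof}

\section{Descending the chromatic tower}\label{sec:descent}

\begin{prop}\label{prop:step}
Let $t \ge 2$. Let $Z_t \to Z_{t-1}$ be a map from a $t$-local space to a $(t-1)$-local space, such that $\Map_*(BG,Z_t) \to \Map_*(BG,Z_{t-1})$ is null. Let $u : U \to Z_t$ be any map, and let $u' : U \to Z_{t-1}$ be the composite. If $(M_tu)^{BG}$ is null, then $(M_{t-1}\Omega u')^{BG}$ is null.
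\end{prop}

\begin{proof}
By naturality, $\mc{T}(M_tu) \circ r_{M_tU}$ factors through $\mc{T}((M_tu)^{BG})$, and so is null. By Proposition~\ref{prop:retract}, $\mc{T}(M_tu)$ is null.

Let $F$ be the fiber of $Z_t \to Z_{t-1}$. We have maps of sequences
$$
\begin{array}{ccccc}
M_tU & \to & L_tU & \to & L_{t-1}U \\
\downarrow & & \downarrow & & \downarrow \\
M_tZ_t & \to & L_tZ_t & \to & L_{t-1}Z_t \\
\downarrow & & \downarrow & & \downarrow \\
F & \to & Z_t & \to & Z_{t-1}.
\end{array}
$$
Apply the functor $\mc{N} = M_{t-1}\Map_*(BG,-)$, which turns each row into a fiber sequence. The connecting maps of the top and bottom rows form a commutative square
$$
\begin{array}{ccc}
\Omega (M_{t-1}U)^{BG} & \longrightarrow & \mc{T}(M_tU) \\
\downarrow & & \downarrow \\
\Omega (M_{t-1}Z_{t-1})^{BG} & \longrightarrow & \mc{N}(F).
\end{array}
$$
The right vertical map factors through $\mc{T}(M_tu)$, so it is null. The map $\mc{N}(Z_t) \to \mc{N}(Z_{t-1})$ is null by hypothesis. Hence $\mc{N}(F)$ splits as the product of $\mc{N}(Z_t)$ and $\Omega\mc{N}(Z_{t-1})$, and the bottom map has a retraction. It follows that the left vertical map, which is $(M_{t-1}\Omega u')^{BG}$, is null.
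\end{proof}

\begin{cor}\label{cor:descent}
Suppose that $K(h)_*\Phi_hY = 0$. Let $E_h \to \cdots \to E_1$ be as in Corollary~\ref{cor:tower}, and write $u_t : Y \to Z(E_t)$ for the comparison map. Then $(M_t\Omega^{h-t}u_t)^{BG}$ is null for $1 \le t \le h$.
\end{cor}

\begin{proof}
For $t = h$ this follows from Lemma~\ref{lem:top} and (\ref{eq:Zlocal}). Now apply Proposition~\ref{prop:step} repeatedly, with $U = \Omega^{h-t}Y$ and the map $\Omega^{h-t}Z(E_t) \to \Omega^{h-t}Z(E_{t-1})$.
\end{proof}

\section{Odd spheres at height one}\label{sec:spheres}

In this section $K^*$ denotes reduced $p$-adic complex $K$-theory, graded by $\ZZ/2$. The group $K^1(T) = K^0(\Sigma T)$ carries the Adams operations $\psi^\lambda$ for $\lambda \in \ZZ_p^\times$, and the operation $\theta$ with $p\theta = \psi^p$. On $K^1(S^{2a+1})$ they act by $\lambda^{a+1}$ and $p^a$ respectively.

\subsection*{A lifting criterion}

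\begin{lem}\label{lem:hurewicz}
Let $D$ be a spectrum with $K^1D = 0$. The map from $[D,S_{K(1)}]$ to the $\ZZ_p^\times$-invariants of $K^0D$ has kernel killed by $4$ and cokernel killed by $2$.
\end{lem}

\begin{proof}
For $p$ odd, $S_{K(1)}$ is the fiber of $\psi^\lambda - 1$ on $KU_p$ for a topological generator $\lambda$, and the map is an isomorphism. For $p = 2$, it is the fiber of $\psi^3 - 1$ on $KO_2$. Complexification $\mathbf{c}$ and realification $\mathbf{r}$ satisfy $\mathbf{rc} = 2$ and $\mathbf{cr} = 1 + \psi^{-1}$. Thus $2$ kills both $KO_2^{-1}D$ and the kernel of $\mathbf{c}$, which bounds the kernel. If $z$ is invariant, then $\mathbf{r}z$ lifts to $[D,S_{K(1)}]$, and the lift has image $2z$.
\end{proof}

Let $q = 2m+1 > \max(d_2,2)$. We use two known results.

First, $S^q$ maps by a $v_1$-periodic equivalence to the $p$th stage of its Goodwillie tower. This stage is $p$-locally the fiber of a map
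$$ \kappa : QS^q \to \Omega^\infty D_q, \qquad D_q = \Sigma^qL(1)_q, $$
and $K^*D_q$ is free of rank one on a class $\xi$ of odd degree. See \cite{AM} and \cite[(1.2) and \S5]{BR}.

Second, $K^*(QS^q)$ is the augmentation ideal of the completed exterior algebra on the classes $\theta^i\iota$, $i \ge 0$, where $\iota$ is the fundamental class \cite{Bousfield96}.

Since $V_2$ is $K$-acyclic, the maps $S^q \to L_1S^q$ and $QS^q \to L_1QS^q$ are isomorphisms on $K^*$.

\begin{lem}\label{lem:lift}
Let $T$ be a $d_2$-connected rationally acyclic suspension with $K^0T = 0$. Suppose that $y \in K^1T$ satisfies $\theta y = p^my$, and $\psi^\lambda y = \lambda^{m+1}y$ for all $\lambda \in \ZZ_p^\times$. Then there is a map $T \to M_1S^q$ along which the generator of $K^1(L_1S^q)$ pulls back to $8y$.
\end{lem}

\begin{proof}
For any spectrum $D$, the map $\Omega^\infty D \to \Omega^\infty L_{K(1)}D$ is a $v_1$-periodic equivalence to a $1$-local space. By Lemma~\ref{lem:test}, we therefore have an exact sequence of groups
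$$ [T,M_1S^q] \to [\Sigma^\infty T, \Sigma^qS_{K(1)}] \xrightarrow{\kappa_*} [\Sigma^\infty T, L_{K(1)}D_q]. $$
Here $\kappa_*$ is a homomorphism because $T$ is a suspension. By Lemma~\ref{lem:hurewicz}, there is an element $\td{y}$ of the middle group with $K$-theory class $2y$. We regard it also as a map $T \to L_1QS^q$, along which $\iota$ pulls back to $2y$.

Modulo the closure of the decomposables we can write $\kappa^*\xi = w(\theta)\iota$, for a power series $w$ over $\ZZ_p$. This class vanishes on $S^q$, so $w(p^m) = 0$. Products vanish in $K^*T$, so the pullback of $\kappa^*\xi$ along $\td{y}$ is $w(\theta)(2y) = 2w(p^m)y = 0$. That is, $\kappa_*\td{y}$ is zero on $K$-theory.

The spectrum $L_{K(1)}D_q$ is $K(1)$-locally invertible. Lemma~\ref{lem:hurewicz}, applied to the smash product of $\Sigma^\infty T$ with its inverse, gives $4\kappa_*\td{y} = 0$. Hence $4\td{y}$ lifts to $M_1S^q$.
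\end{proof}

\subsection*{Classes of large order}

\begin{prop}\label{prop:classes}
Let $k \ge 1$ and $1 \le a \le m-2$, and put
$$ T = (S^{2a} \cup_{p^k} e^{2a+1}) \wedge BC_{p^k} \wedge BC_{p^{2k}}. $$
Then $K^0T = 0$, and $K^1T$ contains an element $y$ of order $p^k$ which satisfies the equations of Lemma~\ref{lem:lift}.
\end{prop}

\begin{proof}
Let $\chi$ be a faithful character of $C_{p^j}$, and write $[x] = \chi^x - 1$ for $x \in \ZZ/p^j$. The nonzero $x$ give a $\ZZ_p$-basis of $K^0BC_{p^j}$, with $\psi^\lambda[x] = [\lambda x]$ and $\psi^p[x] = [px]$. Also $K^1BC_{p^j} = 0$. Thus $K^0T = 0$, and the pinch map to the top cell identifies $K^1T$ with the free $\ZZ/p^k$-module on the tensors $[x] \otimes [x']$ with $x, x' \ne 0$.

Write $\Psi^\lambda$ for the operator which multiplies both $x$ and $x'$ by $\lambda$. On $K^1T$ we have $\psi^\lambda = \lambda^{a+1}\Psi^\lambda$ and $\theta = p^a\Psi^p$. Put $b = m - a \ge 2$. It suffices to find $y$ of order $p^k$ with $\Psi^\lambda y = \lambda^by$, both for all units $\lambda$ and for $\lambda = p$.

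For $0 \le i \le k-1$ let
$$ y_i = \sum_{v \in (\ZZ/p^{2k-i})^\times} v^{-b}\,[p^iv] \otimes [p^iv]. $$
The coefficients are well defined modulo $p^k$, and $\Psi^\lambda y_i = \lambda^by_i$ for units $\lambda$. For $i \le k-2$, each unit modulo $p^{2k-i-1}$ has $p$ lifts modulo $p^{2k-i}$, all with the same coefficient. So $\Psi^py_i = py_{i+1}$. We have $\Psi^py_{k-1} = 0$, because the first tensor factor vanishes.

Now set
$$ y = \sum_{i=0}^{k-1} p^{(b-1)(k-1-i)}y_i. $$
Then $\Psi^py - p^by = -p^{b+(b-1)(k-1)}y_0$, which is zero since $b \ge 2$. The $y_i$ involve disjoint sets of basis elements, and $y_{k-1}$ has order $p^k$. Hence $y$ has order $p^k$.
\end{proof}

\section{The main theorem}\label{sec:main}

Put $c = d_2 + 9$. This depends only on $p$.

\begin{thm}\label{thm:main}
Let $f : X \to X'$ be a map of simply connected finite complexes, and let $h \ge 1$. If $\Phi_h(f)$ is a $K(h)$-equivalence, then $\pi_n(f) \otimes \QQ$ is an isomorphism for $n \ge h + c$.
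\end{thm}

\begin{proof}
The fiber $Y$ satisfies $K(h)_*\Phi_hY = 0$. It suffices to show that $\pi_nY \otimes \QQ = 0$ for $n \ge h + d_2 + 8$. Suppose instead that $g : S^n \to Y$ has infinite order for some such $n$.

Let $N$ and $\ell$ be as in Lemma~\ref{lem:detect}. Choose $k$ so that $p^k$ does not divide $8N$, and put $G = C_{p^k}$. Then choose $E_h \to \cdots \to E_1$ as in Corollary~\ref{cor:tower}. Note that $N$ was fixed before $G$ and the rings $E_t$.

Let $\epsilon \in \{1,2\}$ be such that $q = n - \epsilon$ is odd, and write $q = 2m+1$. Looping once more if $\epsilon = 2$, Lemma~\ref{lem:detect} gives a composite
$$ \nu : S^q \xrightarrow{g} \Omega^\epsilon Y \xrightarrow{\Omega^\epsilon u_1} \Omega^\epsilon Z(E_1) \to \Omega^\infty\Sigma^qE_1 $$
equal to $N$ times the unit. By Corollary~\ref{cor:descent}, the map $(M_1\Omega^{h-1}u_1)^{BG}$ is null. Hence so is $(M_1\Omega^{h-1}\nu)^{BG}$.

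Choose $a$ with $2a \in \{h + d_2,\ h + d_2 + 1\}$. Then $q \ge 2a + 5$, so $a \le m - 2$. The space $T$ of Proposition~\ref{prop:classes} has the form
$$ T = T_0 \wedge S^{h-1} \wedge BG, \qquad T_0 = (S^{2a-h+1} \cup_{p^k} e^{2a-h+2}) \wedge BC_{p^{2k}}. $$
Both $T_0$ and $T$ are $d_2$-connected rationally acyclic suspensions. Apply $[T_0,-]$ to the null map $(M_1\Omega^{h-1}\nu)^{BG}$. By Lemma~\ref{lem:test}, we find that
$$ \nu_* : [T,M_1S^q] \to [T,\Omega^\infty\Sigma^qE_1] $$
is zero.

The residue field of $E_1$ is algebraically closed, so $E_1$ is obtained from $KU_p$ by extending scalars to a ring of Witt vectors. In particular $K^1T$ injects into $[T,\Omega^\infty\Sigma^qE_1]$. Lemma~\ref{lem:lift} and Proposition~\ref{prop:classes} provide an element of $[T,M_1S^q]$ which $\nu_*$ sends to $8Ny$, where $y$ has order $p^k$. This class is nonzero, which is a contradiction.
\end{proof}

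\begin{cor}\label{cor:hyperbolic}
Let $X$ be a simply connected finite complex. If $\pi_nX \otimes \QQ \ne 0$, then $K(h)_*\Phi_hX \ne 0$ for $1 \le h \le n - c$. In particular, if $X$ is rationally hyperbolic, then it has nonzero $v_h$-periodic homotopy groups at every prime and every height.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:main} to $X \to *$.
\end{proof}

\begin{cor}
A $v_h$-periodic equivalence between $(h+c)$-connected finite complexes is a rational equivalence. \qed
\end{cor}

\subsection*{Elliptic complexes}
The descent also gives information about complexes with few or no rational homotopy groups. Let $\eta : \Phi_tX \to L_{T(t)}\Sigma^\infty X$ be the map obtained by applying $\Phi_t$ to $X \to QX$.

\begin{thm}\label{thm:propagate}
Let $X$ be a simply connected finite complex, and suppose that $\eta$ is nonzero on $K(t)$-homology for some $t \ge 1$. Then $K(h)_*\Phi_hX \ne 0$ for every $h \ge t$.
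\end{thm}

\begin{proof}
Suppose that $K(h)_*\Phi_hX = 0$. Apply Corollary~\ref{cor:descent} with $X' = *$ and $G = C_p$, and then apply $\Phi_t$. This shows that the map of function spectra $F(BC_p,\Phi_tu_t)$ is null.

Applying $\Phi_t$ to the Kahn--Priddy theorem shows that the $T(t)$-local sphere is a retract of $L_{T(t)}\Sigma^\infty BC_p$. Hence $\Phi_tu_t$ is null.

Restriction to the augmentation ideal gives a map $\wh{X}(E_t) \to \Omega^\infty(E_t \wedge X)$, whose composite with $u_t$ is the Hurewicz map. Therefore $\eta$ becomes null in $E_t \wedge X$. Since $X \to E_t \wedge X$ is injective on $K(t)$-homology, $\eta$ is zero on $K(t)$-homology, contrary to hypothesis.
\end{proof}

\begin{rmk}
We do not know whether $\Phi_hX \simeq *$ implies $\Phi_{h-1}X \simeq *$ for every simply connected finite complex $X$. Two features of the argument stand in the way. It sees only those periodic classes which the comparison map detects. Moreover, each application of Proposition~\ref{prop:step} costs a loop, while Proposition~\ref{prop:classes} needs the dimension of the sphere to exceed the number of loops. This is the source of the term $h$ in the bound $h + c$.
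\end{rmk}

\end{document}
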